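\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\fr}{\mathfrak}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}

\title{On linearity of finitely generated groups\\ which are residually of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a finitely generated group is linear over a field of characteristic 0 if and only if it is residually of bounded rank. For a finitely generated pro-$p$ group the same condition is equivalent to linearity over $\Z_p[[t]]$.
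\end{abstract}

\section{Introduction}\label{intr}
The \textbf{rank} of a finite group is the least $r$ such that each of its subgroups can be generated by $r$ elements. A group is \textbf{residually of bounded rank} if, for some $r$, its homomorphisms to finite groups of rank at most $r$ separate its elements. A \textbf{pro-$p$ domain} is a complete Noetherian local domain $R$ with finite residue field of characteristic $p$. A pro-$p$ group is \textbf{$R$-linear} if it is a closed subgroup of some $\GL_n(R)$.

By the work of Lazard and of Lubotzky and Mann, a pro-$p$ group is $\Z_p$-linear exactly when the ranks of all its finite quotients are bounded (see \cite{La,DDMS}). For larger pro-$p$ domains $R$ of characteristic 0, Jaikin-Zapirain \cite{Ja} proved that finitely generated $R$-standard groups are $R$-linear, and Casals-Ruiz and Zozaya \cite{CZ} proved that all compact $R$-analytic groups are linear over a field. Both results start from a given analytic structure.

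For abstract groups there is the criterion of Lubotzky \cite{Lu}. A finitely generated group is linear in characteristic 0 if and only if, for some prime $p$, it has a chain $N_1\ge N_2\ge\cdots$ of normal subgroups of finite index, with trivial intersection, such that the $N_1/N_i$ are $p$-groups of bounded rank. The chain and the fixed prime make the inverse limit $p$-adic analytic. Without them, the best result known to us is due to Segal \cite{Se}: a finitely generated group which is residually (finite soluble of bounded rank) is, modulo a nilpotent normal subgroup, a subdirect product of finitely many linear groups. We show that the bound on the rank is the only condition needed.

\begin{theorem}\label{main}
A finitely generated group is linear over a field of characteristic 0 if and only if it is residually of bounded rank.
\end{theorem}

\begin{theorem}\label{prop}
For a finitely generated pro-$p$ group $G$ the following are equivalent.
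\begin{enumerate}
\item $G$ is residually of bounded rank.
\item $G$ is $\Z_p[[t]]$-linear.
\item $G$ is $R$-linear for some pro-$p$ domain $R$ of characteristic 0.
\end{enumerate}
\end{theorem}

Thus the nilpotent subgroup and the solubility can both be removed from Segal's theorem. It also follows that there are only countably many finitely generated groups which are residually of bounded rank. Each of them has soluble word problem, is virtually torsion-free, and is virtually residually $p$ for almost all $p$. Theorem \ref{prop} contains the theorem of \cite{Ja} for Krull dimension at least 2 (Remark \ref{standard}). Finite generation cannot be omitted, as an infinite elementary abelian group shows.

Passing from a residual property to a Noetherian ring is an idea used by Wilson \cite{Wi} and Segal \cite{Se}. The combination of Ado's theorem over a ring with the Baker-Campbell-Hausdorff formula (BCHF) comes from \cite{We,Ja}, and the specialization to uniform groups of bounded dimension from \cite{CZ}.

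Theorem \ref{prop} is proved in Section \ref{fixed}. It takes care of any finite set of primes, so the next three sections deal with large primes. Section \ref{ado} derives a uniform substitute for Ado's theorem from Huneke's uniform Artin-Rees theorem. In Section \ref{liering} this is used to attach a Lie ring to a $p$-group of bounded rank. Section \ref{lietype} allows composition factors of Lie type. Theorem \ref{main} is proved in Section \ref{final}, the only place where the classification of finite simple groups is used.

\section{Pro-$p$ groups which are residually of bounded rank}\label{fixed}
In this section $p$ is fixed. We call a finite $p$-group $P$ \textbf{strongly powerful} if $[P,P]\le P^{p^2}$, and we write $P_n=P^{p^n}$. For generators $a_1,\ldots,a_d$ of $P$ and $x\in\Z_p^d$ put $a^x=a_1^{x_1}\cdots a_d^{x_d}$. We use the following facts from \cite[Chapter 2]{DDMS} and \cite[Lemma 3.1]{Sh}. In a strongly powerful group,
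$$P_n=\{g^{p^n}\mid g\in P\}=\{a^x\mid x\in p^n\Z_p^d\},\qquad [P_n,P_m]\le P_{n+m+2}.$$
Every finite $p$-group of rank at most $r$ has a powerful subgroup $H$ of $(p,r)$-bounded index, and then $H^p$ is strongly powerful.

The main step is that a single analytic formula describes multiplication in all these groups. A power series is \textbf{restricted} if its coefficients tend to 0 $p$-adically.

\begin{prop}\label{collect}
Let $A$ be the ring of restricted power series over $\Z_p$ in variables $c_{ijk},x_i,y_i$, where $1\le i,j,k\le d$. There is $\mu\in A^d$, with $\mu\equiv x+y\pmod{p^2}$, which has the following property. If $P=\langle a_1,\ldots,a_d\rangle$ is strongly powerful and $[a_i,a_j]=\prod_k a_k^{p^2c_{ijk}}$ with $c_{ijk}\in\Z_p$, then
$$a^xa^y=a^{\mu(c,x,y)}\quad\textrm{for all }x,y\in\Z_p^d.$$
\end{prop}
\begin{proof}
Consider all tuples $(P,a,c,x,y)$ as in the statement, with one $P$ from each isomorphism class. Let $\Pi$ be the group of functions which assign to each tuple an element of $P$, and let $\Pi_n$ consist of those with values in $P_n$. We regard the $a_i$ as elements of $\Pi$. Call $f\in A[1/p]$ integral if its values at $\Z_p$-points lie in $\Z_p$. For such $f$ and $g\in\Pi$ the power $g^f\in\Pi$ is defined pointwise.

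Consider descending chains of subgroups $K_n\le\Pi_n$, $n\ge0$, such that all $a_i\in K_0$ and
\begin{itemize}
\item[(i)] $[K_n,K_m]\le K_{n+m+2}$;
\item[(ii)] $g^f\in K_{n+k}$ if $g\in K_n$, $k\ge -n$ and $f\in p^kA$ is integral;
\item[(iii)] $K_n$ contains every infinite product $g_1g_2\cdots$ with $g_j\in K_{n_j}$, $n_j\ge n$ and $n_j\to\infty$.
\end{itemize}
The chain $(\Pi_n)$ is one of them. Let $(K_n)$ be the smallest one.

Let $g\in K_n$ and $h\in K_m$ with $m\ge n$, and let $f$ be as in (ii). The Hall-Petresco formula reads
$$g^fh^f=(gh)^f\prod_{j\ge2}w_j^{\binom fj},\qquad w_j\in\gamma_j(\langle g,h\rangle)\le K_{m+(j-1)(n+2)}.$$
The function $\binom fj$ is integral and lies in $p^{k-(j-1)(n+1)}A$. So the $j$th factor lies in $K_{m+k+j-1}$, and
\begin{equation}\label{power}
(gh)^f\equiv g^fh^f\pmod{K_{m+k+1}}.
\end{equation}
In particular $g\mapsto g^f$ induces a homomorphism $K_n/K_{n+1}\to K_{n+k}/K_{n+k+1}$. Now use (\ref{power}) and the identity $[g^f,h]=g^{-f}(g[g,h])^f$ in each argument of the commutator. For $f\in p^nA$ and $f'\in p^mA$, with $n,m\ge0$, we get
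\begin{equation}\label{comm}
[a_i^f,a_j^{f'}]\equiv[a_i,a_j]^{ff'}\equiv\prod_ka_k^{p^2c_{ijk}ff'}\pmod{K_{n+m+3}}.
\end{equation}

Let $K_n'\le K_n$ be generated by $K_{n+1}$ and all $a_i^f$ with $f\in p^nA$. The chain $(K_n')$ satisfies (i) by (\ref{comm}) and (ii) by (\ref{power}). It satisfies (iii) because a tail of the product lies in $K_{n+1}$. By minimality $K_n'=K_n$.

We have $a^xa^y\equiv a^{x+y}\pmod{K_2}$. Suppose that $a^xa^y\equiv a^f\pmod{K_n}$ with $f\in A^d$. Since $K_n=K_n'$ is central in $K_0$ modulo $K_{n+1}$, there is $f'\in p^nA^d$ with $a^xa^y\equiv a^{f+f'}\pmod{K_{n+1}}$. These approximations converge to the required $\mu$.
\end{proof}

The next lemma is well known.

\begin{lemma}\label{basis}
A strongly powerful group $P$ has generators $a_i$, of orders $p^{n_i}$, such that $x\mapsto a^x$ induces a bijection $\prod\Z/p^{n_i}\Z\to P$.
\end{lemma}
\begin{proof}
The proof of (\ref{power}) gives $(gh)^{p^n}\equiv g^{p^n}h^{p^n}\pmod{P_{m+n+1}}$ for $g\in P$ and $h\in P_m$. So taking $p^n$th powers induces surjective linear maps $P/P_1\to P_n/P_{n+1}$. Choose a basis $a_iP_1$ adapted to the ascending chain of their kernels, and let $n_i$ be the first $n$ for which $a_iP_1$ is in the kernel. Then $|P|=\prod p^{n_i}$.

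If $a_i^{p^{n_i}}\in P_m$ with $m>n_i$, write this element as $h^{-p^{n_i}}$ with $h\in P_{m-n_i}$. Then $(a_ih)^{p^{n_i}}\in P_{m+1}$. After finitely many such changes $a_i^{p^{n_i}}=1$. The map in the statement is now a surjection between sets of equal size.
\end{proof}

\begin{lemma}\label{onevar}
If $R$ is a pro-$p$ domain of characteristic 0, then $\GL_n(R)$ embeds continuously in some $\GL_m(\Z_p[[t]])$.
\end{lemma}
\begin{proof}
By Cohen's theorem $R$ is finite over a subring $R_0=\Z_p[[t_1,\ldots,t_k]]$. Put $S=\Z_p[[t]]$ and choose $f_1,\ldots,f_k\in S$ whose reductions modulo $p$ are algebraically independent over $\F_p$. The continuous homomorphism $R_0\to S$ given by $t_i\mapsto pf_i$ is injective. Indeed, if $0\ne F\in R_0$, then $F(pt_1,\ldots,pt_k)$ is a power of $p$ times a restricted series whose reduction is a non-zero polynomial.

The double dual of the $S$-module $S\otimes_{R_0}R^n$ is free, because $S$ is regular local of dimension 2. It contains $R^n$, because $R^n$ embeds in a free $R_0$-module. So $\GL_n(R)$ acts faithfully on it. The action comes from an $R_0$-linear map on $M_n(R)$, and hence is continuous.
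\end{proof}

\begin{proof}[Proof of Theorem \ref{prop}]
Conditions 2 and 3 are equivalent by Lemma \ref{onevar}. Condition 2 implies 1, since the evaluations at points of $p\Z_p$ separate the elements of $\Z_p[[t]]$, and the finite quotients of $\GL_n(\Z_p)$ have bounded rank.

Assume 1. Linearity over $\Z_p[[t]]$ passes to finite direct products and, by induction of representations, up from open subgroups. Since $G$ has finitely many subgroups of each finite index, we may assume that $G\le\prod_{i\in I}P(i)$, where the $P(i)$ are strongly powerful and $d$-generated. In each $P(i)$ choose $d$ generators as in Lemma \ref{basis}, allowing trivial ones. Choose also the constants $c$ and the coordinates of a fixed finite generating set of $G$. This gives finitely many elements of the ring $\Z_p^I$. After splitting $I$ into finitely many parts, we may assume that they are constant modulo $p$. Then the closed subring $B$ which they generate is a quotient of a power series ring over $\Z_p$, and its maximal ideal $\fr m$ lies in $p\Z_p^I$.

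By Lemma \ref{basis} the fibres of the map $B^d\to\prod P(i)$, $x\mapsto a^x$, are the cosets of a $B$-submodule $N$. By Proposition \ref{collect} the image is a closed subgroup, and it contains $G$. So the finitely generated module $M=B^d/N$ is a group containing $G$, with multiplication induced by $\mu$. As $\mu$ has coefficients in $B$, the multiplication descends to $M/\fr bM$ for every ideal $\fr b$.

Take a primary decomposition of $0$ in $M$. The intersection $M_0$ of the components whose primes do not contain $p$ is killed by some $p^s$. Since $\fr m\subseteq p\Z_p^I$, it is killed by $\fr m^s$, and so it is finite.

Let $M'$ be a component whose prime $\fr p$ does not contain $p$, and let $\fr p^mM\subseteq M'$. The ring $B/\fr p$ is finite over a subring $R_0=\Z_p[[t_1,\ldots,t_k]]$, which we lift to $B$. Then $M/\fr p^mM$ is a finitely generated $R_0$-module, and its quotient $M/M'$ is torsion-free. For $\tau\in(p\Z_p)^k$ put $\fr b=\fr p^m+\sum(t_i-\tau_i)B$, and let $L_\tau$ be $M/\fr bM$ modulo its $\Z_p$-torsion. The $L_\tau$ are free $\Z_p$-modules of rank bounded independently of $\tau$. Since $M/M'$ embeds in a free $R_0$-module, an element of $M$ which vanishes in all $L_\tau$ lies in $M'$.

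The multiplication descends to $L_\tau$. Indeed, let $z\in B^d$ vanish in $L_\tau$. The image of $\mu(c,x+\lambda z,y)-\mu(c,x,y)$ in $L_\tau$ is a restricted power series in $\lambda\in\Z_p$. It vanishes for all $\lambda$ near 0, and hence for $\lambda=1$. The second argument is treated in the same way.

In coordinates, the group law on $L_\tau$ is $x+y+p^2\nu(x,y)$, where $\nu$ is restricted over $\Z_p$ and $\nu(x,0)=\nu(0,y)=0$. So the $p^nL_\tau$ are normal subgroups, $L_\tau/p^2L_\tau$ is abelian, and $x^p\equiv px\pmod{p^{2n+2}L_\tau}$ for $x\in p^nL_\tau$. Hence $L_\tau$ is a uniform group whose dimension is its rank as a module.

A uniform group of dimension $e$ embeds in $\GL_n(\Z_p)$ with $n$ depending only on $p$ and $e$ (see \cite[Section 2.3]{CZ}). Therefore an open subgroup of $G$ which meets $M_0$ trivially embeds in $\GL_n(\Z_p^J)$ for some $n$ and some set $J$. Splitting $J$ as before, we may assume that the matrix entries generate a complete Noetherian local ring. This ring is reduced and has no $p$-torsion, so it embeds in a finite product of pro-$p$ domains of characteristic 0. Lemma \ref{onevar} now gives 2.
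\end{proof}

\begin{remark}\label{standard}
Let $G$ be an $R$-standard group, where $R$ has characteristic 0, and take $R_0\subseteq R$ as in Lemma \ref{onevar}. Let $R_\tau$ be $R/\sum(t_i-\tau_i)R$ modulo torsion. These local rings are $\Z_p$-free of bounded rank and separate the elements of $R$. Over $R_\tau$ the formal group law of $G$ defines a group in which the points with coordinates in $p^2R_\tau$ form a uniform subgroup of bounded index and dimension. So $G$ is residually of bounded rank. If $G$ is finitely generated and $R$ has Krull dimension at least 2, then $\Z_p[[t]]\subseteq R$ and $G$ is $R$-linear by Theorem \ref{prop}.
\end{remark}

\section{A uniform substitute for the Ado theorem}\label{ado}
From now on \textbf{bounded} means bounded in terms of $r$ alone, and a prime is \textbf{large} if it exceeds a suitable bounded number. The rank of a finite ring or module is the rank of its additive group. By $\OO$ we denote the ring of integers of an unramified extension of $\Q_p$.

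\begin{theorem}\label{unifado}
There is a bounded $n$ with the following property. Let $p$ be large, let $\OO$ have degree at most $r$, and let $L$ be a finite Lie $\OO$-algebra of rank at most $r$. Let a group $T$ act on $L$ so that $L$ is the direct sum of eigenspaces for characters $T\to\OO^\times$. Then there are a finite associative $\OO$-algebra $\Lambda$ of rank at most $n$ with an action of $T$, a $T$-invariant Lie subalgebra $\tilde L\subseteq\Lambda$ and a $T$-equivariant epimorphism $\pi\colon\tilde L\to L$ such that
\begin{enumerate}
\item the ideal $J$ of $\Lambda$ generated by $\ker\pi$ satisfies $J^n=0$;
\item if $N$ is a nilpotent ideal of $L$, then $\pi^{-1}(N)$ generates a nilpotent ideal of $\Lambda$.
\end{enumerate}
\end{theorem}

We need two facts about a finitely generated module $M$ over a finitely generated commutative ring $B$.
\begin{itemize}
\item[(A)] There are finitely many Artinian local rings $A=B_{\fr p}/\fr p^sB_{\fr p}$ containing $\Q$ such that the kernel of $M\to\prod A\otimes_BM$ has finite exponent. This follows from primary decomposition. Each $A$ is finite-dimensional over a coefficient field $k$.
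\item[(B)] (Huneke \cite[Theorem 4.12]{Hu}) For every submodule $M'\subseteq M$ there is $h$ such that $M'\cap I^hM\subseteq IM'$ for all ideals $I$ of $B$.
\end{itemize}

\begin{lemma}\label{fieldado}
A finite-dimensional Lie algebra $\fr g$ over a field of characteristic 0 has a faithful finite-dimensional module all of whose composition factors occur in tensor powers $\fr g^{\otimes j}$, $j\ge0$.
\end{lemma}
\begin{proof}
By Ado's theorem $\fr g$ is linear. Its algebraic hull is $\fr h=\fr u\rtimes\fr r$, with $\fr u$ nilpotent and $\fr r$ reductive, and $[\fr h,\fr h]=[\fr g,\fr g]$. Let $\fr u$ act on $U(\fr u)/\fr u^cU(\fr u)$ by left multiplication, and let $\fr r$ act by derivations. For large $c$ the action of $\fr u$ is faithful, by Birkhoff's theorem. The composition factors over $\fr g$ occur in tensor powers of $\fr u/[\fr u,\fr u]$. As $\fr g$ acts trivially on $\fr h/\fr g$, they occur in tensor powers of $\fr g$.

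Add the adjoint module and a faithful nilpotent module for $\fr g/[\fr g,\fr g]$. An element of the kernel is central and lies in $[\fr g,\fr g]$. Its image in $\fr r$ is then a central element of the semisimple algebra $[\fr r,\fr r]$. So the element lies in $\fr u$, and it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unifado}]
We first make a construction which depends only on a set $\Sigma\subseteq\{1,\ldots,r\}^3$. Let $B$ be the polynomial ring over $\Z$ in variables $u$, $b_1,\ldots,b_r$ and $c_{ijk}$, $(i,j,k)\in\Sigma$. Put $c_{ijk}=0$ outside $\Sigma$. Let $\LL$ be the Lie $B$-algebra with generators $e_1,\ldots,e_r$ and relations
$$b_ie_i=0,\qquad [e_i,e_j]=\sum_kc_{ijk}e_k.$$
Let $\Delta$ be the kernel of the multiplication $B\otimes_\Z B\to B$, and put
$$\LL'=(B\otimes_\Z\LL)/\Delta^m(B\otimes_\Z\LL).$$
We regard $\LL'$ as a Lie $B$-algebra through the left factor. It is a finitely generated $B$-module, and $\LL'/\Delta\LL'=\LL$. Let $U$ be its enveloping algebra over $B$, let $\fr a$ be the annihilator in $U$ of $V=\bigoplus_{j\le l}(\LL')^{\otimes_Bj}$, and put $\mathcal A=U/\fr a^l$. By the Cayley-Hamilton theorem every element of $\LL'$ is integral over $B$ modulo $\fr a$, and hence in $\mathcal A$. Since $U$ is spanned by ordered monomials, $\mathcal A$ is a finitely generated $B$-module.

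We claim that, for suitable $m$ and $l$, the image in $\LL$ of $\ker(\LL'\to\mathcal A)$ has finite exponent. Apply (A) to $\LL$. For one of the resulting rings $A$, with coefficient field $k$, put $\fr g=A\otimes_B\LL$ and regard it as a Lie $k$-algebra. The image of $\Delta$ in the Artinian local ring $A\otimes_kA$ is nilpotent. So for large $m$ we get a homomorphism of Lie $B$-algebras
$$\LL'\to A\otimes_k\fr g.$$
The $k$-span of the image of $B$ in $A$ is a finite-dimensional subalgebra, so it is closed under inverses and equals $A$. Hence the image of $\LL'$ spans $A\otimes_k\fr g$ over $A$. It follows that $\fr a$ kills $A\otimes_k\fr g^{\otimes_kj}$ for $j\le l$. Let $W$ be the $\fr g$-module from Lemma \ref{fieldado}. For large $l$ the ideal $\fr a^l$ kills $A\otimes_kW$, which is a faithful module for $A\otimes_k\fr g$. So $\ker(\LL'\to\mathcal A)$ vanishes in $A\otimes_k\fr g$, and therefore in its quotient $\fr g$. This proves the claim.

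Let $\LL''$ be the image of $\LL'$ in $\mathcal A$, and take $h$ from (B) for $\LL''\subseteq\mathcal A$. There are finitely many $\Sigma$, so $m$, $l$, $h$ and the exponent in the claim are bounded.

Now write $L=\bigoplus_{i=1}^r(\OO/b_i\OO)e_i$, allowing zero summands, where $T$ acts on $e_i$ by a character $\chi_i$. The structure constants can be chosen with support in $\Sigma=\{(i,j,k)\mid\chi_i\chi_j=\chi_k\}$. Let $p^sL=0$ with $s\ge1$. Sending $u$ to a generator of $\OO$ over $\Z_p$, we obtain an epimorphism $B\to\OO/p^s\OO$, with kernel $I$ say, such that $\LL/I\LL=L$. Put
$$\Lambda=\mathcal A/I^h\mathcal A,$$
and let $\tilde L$ be the image of $\LL'$ in $\Lambda$. The ideal $I$ has a bounded number of generators, so $B/I^h$ and $\Lambda$ have bounded rank. By Hensel's lemma $B/I^h$ is an $\OO$-algebra, compatibly with its map to $\OO/p^s\OO$.

Since $p$ is large, the claim shows that $\LL'\to L$ factors through $\LL''$. By the choice of $h$ it factors through $\tilde L$, and this defines $\pi$. The whole construction is graded by the group of characters of $T$, with $e_i$ of degree $\chi_i$ and $B$ of trivial degree. The grading gives the action of $T$.

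The kernel of $\pi$ is the image of $\Delta\LL'+I\LL'$. Filter $V$ by the total power of $\Delta$ in the tensor factors. The terms are $U$-submodules, and $\Delta\LL'$ maps each of them into the next. So the $ml$th power of the ideal generated by $\Delta\LL'$ lies in $\fr a$. This gives 1.

For 2, let $\fr n$ be the ideal of $U$ generated by the preimage of $N$ in $\LL'$. The powers of $\Delta$ filter $\LL'/I\LL'$ with factors which are quotients of sums of copies of $L$. So $\fr n$ acts nilpotently on $\LL'/I\LL'$, and hence on $V/IV$. Since $U/\fr a$ embeds in a finite sum of copies of $V$, the ordinary Artin-Rees lemma shows that a power of $\fr n$ lies in $\fr a+IU$. The last ideal has nilpotent image in $\Lambda$.
\end{proof}

\section{Lie ring of a $p$-group of bounded rank}\label{liering}
By a \textbf{lattice} we mean a residually nilpotent Lie algebra which is a free $\Z_p$-module of finite dimension. On a lattice of dimension less than $p$ the BCHF defines a pro-$p$ group. Its closed subgroups are the Lie subalgebras, and its closed normal subgroups are the ideals (\cite[Theorem B]{GK}).

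Let $\hat L$ be a lattice of dimension $D<p/2$ and let $N$ be an open ideal. The set $\{(x,y)\mid x-y\in N\}$ is a subalgebra of $\hat L\times\hat L$, and so it is a subgroup containing the diagonal. Hence the additive and multiplicative cosets of $N$ coincide. Thus $\hat L/N$ is both a Lie ring and a group. We call it a \textbf{Lazard pair} of dimension at most $D$. Looking at graphs, we see that a map between Lazard pairs is a group homomorphism if and only if it is a Lie homomorphism. In particular, each of the two structures determines the other.

\begin{prop}\label{lazard}
If $p$ is large, every finite $p$-group of rank at most $r$ is the group of a Lazard pair of bounded dimension.
\end{prop}

We first define exponentials in a finite ring $\Lambda$ of $p$-power order and bounded rank, for large $p$. By the Cayley-Hamilton theorem a nilpotent $x\in\Lambda$ is a root of a monic $f\in\Z_p[t]$ with $f\equiv t^m\pmod p$ and $m$ bounded. The series $\exp t$ and $\log(1+t)$ converge in $\Z_p[t]/(f)$, and we define $\exp x$ and $\log(1+x)$ as their images. Two choices $f$ and $g$ give the same result, as one sees by using $fg$. The two maps are mutually inverse, and $\exp x\in1+x\Z[x]$. In a Lazard pair of bounded dimension, conjugation by $x$ is $\exp(\ad x)$, because this holds in the lattice.

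\begin{lemma}\label{exp}
Let $\Lambda$ be as above, and let $\tilde L$ be a Lie subring contained in a nilpotent ideal. Then $\exp\tilde L$ is a group, and it forms with $\tilde L$ a Lazard pair of bounded dimension.
\end{lemma}
\begin{proof}
Take an additive epimorphism $\Z_p^m\to\Lambda$ with $m$ minimal. Let $\mathcal N\subseteq M_m(\Z_p)$ consist of the matrices which induce left multiplication by an element of the nilpotent ideal. It is an associative algebra whose image in $M_m(\F_p)$ is nilpotent. So its powers tend to 0, and $\mathcal N^{m^2+1}\subseteq p\mathcal N$. Hence $\exp$, $\log$ and the BCHF converge on $\mathcal N$ and satisfy the usual identities. The preimage of $\tilde L$ in $\mathcal N$ is the required lattice.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lazard}]
By Theorem \ref{unifado} and Lemma \ref{exp}, for large $p$ every nilpotent Lie ring of $p$-power order and rank at most $r$ belongs to a Lazard pair of dimension at most some $D(r)$. Put $D=D(r^2)$ and $D'=D(3D+1)$. We show by induction on $|P|$ that a $p$-group $P$ of rank at most $r$ belongs to a pair of dimension at most $D$.

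Let $C\le P$ be central of order $p$. By induction $P/C$ is a quotient of a lattice $\hat L$ of dimension at most $D$. The fibre product $E=\hat L\times_{P/C}P$ is a central extension of $\hat L$ by $C$. The group $p\hat L$ is uniform, so $H^2(p\hat L,\F_p)$ is spanned by products of classes of degree 1 (\cite[V.2.2]{La}). Hence the extension splits over $p^2\hat L$. Let $\Phi$ be the Frattini subgroup of the preimage of $p^2\hat L$ in $E$. Then $\Phi\cap C=1$, so $E$ embeds in $\hat L\times E/\Phi$. Moreover $|E/\Phi|\le p^{3D+1}$.

The classical Lazard correspondence (\cite[Chapter 10]{Kh}) attaches a Lie ring to $E/\Phi$. This ring is a quotient of a lattice $\hat L'$ of dimension at most $D'$. The term of degree $j$ of the BCHF takes values in
$$p^{\lfloor (j-1)/D'\rfloor-\lfloor(j-1)/(p-1)\rfloor}\hat L'.$$
For large $p$ and $j\ge p$ this lies in $p^{3D+1}\hat L'$. So $E/\Phi$ is a quotient of $\hat L'$ also as a group.

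Thus $P$ is a quotient of a closed subgroup of $\hat L\times\hat L'$, and it belongs to a Lazard pair. Let $L$ be its Lie ring. The set $\{x\in L\mid px=0\}$ is a subgroup of exponent $p$ and rank at most $r$. A maximal abelian normal subgroup of it has order at most $p^r$, and the quotient is a $p$-subgroup of $\GL_r(\F_p)$. So its order is at most $p^{r^2}$, and $L$ has rank at most $r^2$. Therefore $L$ belongs to a pair of dimension at most $D$. Since the Lie ring determines the group, the group of that pair is $P$.
\end{proof}

Taking inverse limits, we obtain in the same way a functorial Lie ring for every pro-$p$ group of bounded rank, when $p$ is large.

\section{Extensions of $p$-groups by groups of Lie type}\label{lietype}
Let $\mathcal Y(r,p)$ be the class of finite groups $Q$ of rank at most $r$ having a normal $p$-subgroup $P$ with
$$Q/P=\bS(\F_p)\times T.$$
Here $\bS$ is a simply connected semisimple group scheme over $\Z_p$ of dimension at most $r$, possibly trivial, and $T$ is an abelian $p'$-subgroup of $\GL_r(\F_p)$. Groups over extensions of $\F_p$ are included by restriction of scalars. For a group $U$ of automorphisms of a module we write $(U-1)^n=0$ if all products of $n$ elements of the form $u-1$ vanish.

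\begin{theorem}\label{cover}
There is a bounded $n$ with the following property. If $p>n$ and $Q\in\mathcal Y(r,p)$, then $Q\cong\tilde Q/U$, where $\tilde Q$ is a group of automorphisms of a finite abelian $p$-group of rank at most $n$ and $(U-1)^n=0$.
\end{theorem}

Throughout the section $p$ is large. Put $K=\bS(\Z_p)$ and let $\fr s$ be the Lie algebra of $\bS$ over $\Z_p$. The kernel of $K\to\bS(\F_p)$ is $K_1=\exp(p\fr s)$. Choose $\OO$ of bounded degree which splits $\bS$ and contains the values of the characters of $T$. Let $V_\lambda$ be the Weyl modules over $\OO$.

Only finitely many root systems occur. So for bounded $\lambda$ the modules $V_\lambda/pV_\lambda$ are absolutely simple and pairwise non-isomorphic, both over $K$ and over $\fr s$. Duals and tensor products of these $V_\lambda$ are direct sums of Weyl modules (see \cite{Jan}). Conversely, every simple module of bounded dimension over $\OO/p\OO$ is $V_\lambda/pV_\lambda$ for some bounded $\lambda$. For $K$ this follows from Steinberg's restriction theorem, since a simple module with restricted highest weight $\lambda$ has dimension greater than $\langle\lambda,\alpha^\vee\rangle$ for each simple root $\alpha$. For $\fr s$ it follows from characteristic 0 by the Lefschetz principle.

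\begin{lemma}\label{white}
Let $M$ be a finite module of $p$-power order and bounded rank for $K$ or for $\fr s$. Then its cohomology vanishes in degrees 1 and 2.
\end{lemma}
\begin{proof}
After extending scalars and passing to composition factors, we may assume that $M=V_\lambda/pV_\lambda$. For $\fr s$ the standard complex is obtained by reduction from one of finitely many complexes of free abelian groups of finite rank. So the statement follows from Whitehead's lemmas.

For $K$, choose a Borel subgroup of $\bS$ and a maximal torus $\mathbf T$ in it. Let $\fr b=\fr t\oplus\fr n$ be the corresponding Lie algebras. The group $I=\exp(\fr n)K_1$ is a Sylow pro-$p$ subgroup of $K$, with Lie ring $\fr i=\fr n+p\fr s$. It is normalized by the Teichm\"uller lift $T_0$ of $\mathbf T(\F_p)$, and restriction embeds $H^j(K,M)$ in $H^j(I,M)^{T_0}$.

By Section \ref{liering}, extensions of $I$ by $M$ give extensions of $\fr i$ by $M$, and complements correspond to complements, compatibly with conjugation by $M$. Since $\fr i$ is free over $\Z_p$, we get for $j=1,2$ a $T_0$-equivariant map $H^j(I,M)\to H^j(\fr i,M)$ which sends only 0 to 0. It remains to prove that $H^j(\fr i,M)^{T_0}=0$.

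The characters of $\mathbf T$ which are trivial on $T_0$ form the image of $p\phi-1$, where $\phi$ is an automorphism of the root system. So no bounded non-zero weight is trivial on $T_0$, and the $T_0$-invariant cochains are those of weight 0. Also $\fr i/p\fr i$ is the reduction of $\fr n\ltimes(\fr s/\fr n)$, where the ideal $\fr s/\fr n$ is abelian and acts trivially on $M$. As before, it is enough to prove the corresponding vanishing over $\C$.

We now work over $\C$, where $(\fr s/\fr n)^*\cong\fr b$. By the Hochschild-Serre spectral sequence we need
$$H^a(\fr n,\textstyle\bigwedge^b\fr b\otimes V_\lambda)^{\fr t}=0\qquad\textrm{for }1\le a+b\le2.$$
Let $X$ be the flag variety, and let $\mathcal B\subseteq\fr s\otimes\OO_X$ be the bundle of Borel subalgebras. By \cite{Bo} the space above is $(H^a(X,\bigwedge^b\mathcal B)\otimes V_\lambda)^{\fr s}$. Moreover $H^a(X,\OO_X)=0$ for $a>0$, and $H^0(X,T_X)=\fr s$ for the tangent bundle $T_X$. This settles $b=0$. If $a=0$, a section of $\bigwedge^b\mathcal B$ is a constant vector of $\bigwedge^b\fr s$. It is zero because the Borel subalgebras have zero intersection. Finally, the exact sequence
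$$0\to\mathcal B\to\fr s\otimes\OO_X\to T_X\to0$$
gives $H^1(X,\mathcal B)=0$.
\end{proof}

\begin{lemma}\label{integrate}
On finite $\OO$-modules of bounded rank, actions of $K$ correspond bijectively to actions of $\fr s$. The correspondence preserves homomorphisms, submodules and tensor products. For $X\in p\fr s$, the element $\exp X$ acts as the exponential of the action of $X$.
\end{lemma}
\begin{proof}
For either kind of action, $\Hom(V_\lambda,-)$ is exact on these modules by Lemma \ref{white}. So, by induction on the length, the natural map
$$\bigoplus_\lambda V_\lambda\otimes\Hom(V_\lambda,M)\to M$$
is an isomorphism. Thus both kinds of modules are described by the same families of multiplicity modules. All the statements reduce to the corresponding ones for the $V_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
For each chief factor $M$ of $Q$ inside $P$ we have $H^2(K\times T,M)=H^2(K,M^T)=0$. So $K\times T\to Q/P$ lifts to a homomorphism $\iota\colon K\times T\to Q$. Let $L$ be the Lie ring of $P$, and put $L_\OO=\OO\otimes L$ and $\fr s_\OO=\OO\otimes\fr s$. The group $K\times T$ acts on $L$ by conjugation. By Lemma \ref{integrate}, $\fr s$ acts on $L_\OO$ by derivations which commute with $T$.

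The restriction $K_1\to P$ of $\iota$ is a Lie homomorphism $\iota\colon p\fr s\to L$. It is equivariant for $K\times T$, and hence for $\fr s$. For $X\in p\fr s$, the action of $X$ on $L_\OO$ and the map $\ad\iota(X)$ have the same exponential, so they are equal. Therefore we can form the Lie algebra
$$\fr q=(L_\OO\rtimes\fr s_\OO)/\{(\iota(X),-X)\mid X\in p\fr s_\OO\}.$$
It is finite of bounded rank and contains $L_\OO$ as a nilpotent ideal. The group $T$ acts on it and fixes the image of $\fr s$.

Apply Theorem \ref{unifado} to obtain $\tilde{\fr q}\subseteq\Lambda$, $\pi\colon\tilde{\fr q}\to\fr q$ and $J$. The map $\tilde{\fr q}^T\to\fr q^T$ is onto and has nilpotent kernel. So by Lemma \ref{white} the map $\fr s\to\fr q^T$ lifts to $\sigma\colon\fr s\to\tilde{\fr q}^T$. Left multiplication by $\sigma(\fr s)$ corresponds to an action of $K$ on $\Lambda$ which commutes with $T$ and with right multiplications. This action is left multiplication through a homomorphism $\sigma\colon K\to(\Lambda^T)^\times$.

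The multiplication $\Lambda\otimes\Lambda\to\Lambda$ is a map of $\fr s$-modules if we use the left action, minus the right action, and the adjoint action on the three copies of $\Lambda$. It is therefore a map of $K$-modules. It follows that the adjoint action of $\fr s$ corresponds to conjugation by $\sigma(K)$. So $\sigma(K)$ normalizes $\tilde{\fr q}$, and $\pi$ is equivariant for $K\times T$.

By Lemma \ref{exp}, $\tilde P=\exp\pi^{-1}(L)$ is a group, and $\pi$ induces an equivariant epimorphism $\tilde P\to P$. For $k=\exp X\in K_1$ we have
\begin{equation}\label{glue}
\sigma(k)=\exp\sigma(X)\in\tilde P,\qquad\pi(\sigma(k))=\iota(k).
\end{equation}
Let $W$ be a faithful $\F_p[Q/P]$-module of bounded dimension. The group $\tilde P\rtimes(K\times T)$ maps onto $Q$ by $(x,k,t)\mapsto\pi(x)\iota(k,t)$. It acts on $W$ through $Q/P$, and on $\Lambda$ by $\lambda\mapsto x\sigma(k)t(\lambda)$. Let $\tilde Q$ be its image in $\Aut(\Lambda\oplus W)$.

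An element acting trivially on $W$ has the form $(x,k,1)$ with $k\in K_1$. By (\ref{glue}) it acts on $\Lambda$ as left multiplication by $y=x\sigma(k)\in\tilde P$, and its image in $Q$ is $\pi(y)$. Hence the map to $Q$ factors through $\tilde Q$. The kernel $U$ of $\tilde Q\to Q$ acts trivially on $W$, and it acts on $\Lambda$ by elements of $\exp(\ker\pi)\subseteq1+J$. Since a bounded power of $J$ is zero, the proof is complete.
\end{proof}

\section{Linearity of discrete groups}\label{final}
Here linear means linear in characteristic 0. For finitely generated groups this is the same as linear over $\C$, so the property passes to finite direct products. We first remove the subgroups $U$ of Theorem \ref{cover}, for almost all primes at once.

\begin{lemma}\label{unip}
Let $M_i$ be finite abelian $p_i$-groups of rank at most $n$, with $p_i>n$. Let $\Gamma\le\prod\Aut M_i$ be finitely generated, and let $U_i\le\Aut M_i$ be subgroups normalized by $\Gamma$ with $(U_i-1)^n=0$. Then there are $e\ge1$ and a linear representation of $\Gamma$ whose kernel contains $\Gamma\cap\prod U_i$ and projects into $U_i$ whenever $p_i\nmid e$.
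\end{lemma}
\begin{proof}
The module $M=\prod M_i$ over $C=\prod\Z_{p_i}$ has generators $m_1,\ldots,m_n$. Choose a finitely generated subring $B\subseteq C$ containing $1/n!$ such that $\Gamma$ preserves $\sum Bm_j$. The $B$-span $\Lambda$ of $\Gamma$ in $\End_C(M)$ acts faithfully on $\sum Bm_j$, so it is a finitely generated $B$-module.

We truncate $\exp$ and $\log$ below degree $n$. By the classical Lazard correspondence each $\log U_i$ is a Lie ring. Hence $\fr u=\Lambda\cap\prod\log U_i$ is a Lie $B$-subalgebra of $\Lambda$, normalized by $\Gamma$, with $\fr u^n=0$.

Apply (A) to $\Lambda\oplus\Lambda/\fr u$. For each resulting ring $A$, with coefficient field $k$, let $\fr u_A$ be the $A$-span of the image of $\fr u$ in the finite-dimensional $k$-algebra $\Lambda_A=A\otimes_B\Lambda$. Then $\exp\fr u_A$ is an algebraic subgroup of $\Lambda_A^\times$, and $\Gamma$ maps into its normalizer. The quotient of the normalizer by $\exp\fr u_A$ is a linear algebraic group over $k$. Take the sum of the representations of $\Gamma$ obtained in this way.

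Its kernel contains $\Gamma\cap\prod U_i$, since this group lies in $\exp\fr u$. Conversely, let $g$ be in the kernel. Then $(g-1)^n\in\Lambda$ and $\log g+\fr u\in\Lambda/\fr u$ vanish over each $A$. So they are killed by the exponent $e$ given by (A). If $p_i\nmid e$, this gives $(g_i-1)^n=0$ and $\log g_i\in\log U_i$. Therefore $g_i\in U_i$.
\end{proof}

Call a class $\mathcal X$ of finite groups \textbf{good} if every finitely generated subgroup of a cartesian product of $\mathcal X$-groups is linear. A finite union of good classes is good.

\begin{lemma}\label{good}
Let $\mathcal X$ be good and let $m\ge1$. The following classes are good:
\begin{enumerate}
\item subgroups of finite direct products of $\mathcal X$-groups;
\item groups having an $\mathcal X$-subgroup of index at most $m$;
\item quotients of $\mathcal X$-groups by normal subgroups of order at most $m$.
\end{enumerate}
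\end{lemma}
\begin{proof}
The first statement is clear. For 2, the subgroups of index at most $m$ in a finitely generated group have an intersection of finite index, and we induce a faithful representation of this intersection. For 3, lift the generators to the product of the $\mathcal X$-groups. This presents the given group as a quotient of a finitely generated linear group by a normal subgroup of finite exponent. That subgroup is finite by Burnside's theorem. By Malcev's theorem on residual finiteness it meets some subgroup of finite index trivially. So the quotient has a linear subgroup of finite index.
\end{proof}

\begin{prop}\label{Ygood}
The class $\mathcal Y(r)=\bigcup_p\mathcal Y(r,p)$ is good.
\end{prop}
\begin{proof}
For fixed $p$ the $p$-groups of rank at most $r$ form a good class, by Theorem \ref{prop} applied to the closure of the given subgroup. So each $\mathcal Y(r,p)$ is good, by Lemma \ref{good}.

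Let $\Gamma\le\prod Q_i$ be finitely generated, with $Q_i\in\mathcal Y(r,p_i)$. For $p_i>n$ write $Q_i=\tilde Q_i/U_i$ as in Theorem \ref{cover}. Lift the generators of $\Gamma$ to $\prod_{p_i>n}\tilde Q_i$, and apply Lemma \ref{unip} to the group which they generate. The resulting representation factors through the projection of $\Gamma$ to $\prod_{p_i>n}Q_i$. So we obtain a representation of $\Gamma$ whose kernel has trivial image in $Q_i$ whenever $p_i$ lies outside a finite set. The projection of $\Gamma$ to the product of the remaining $Q_i$ is linear by the first paragraph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A finitely generated linear group embeds in some $\GL_n(\Z_p)$ (see \cite[Interlude B]{DDMS}), so it is residually of bounded rank.

For the converse we must show that the finite groups of rank at most $r$ form a good class. Every non-trivial finite group is a subdirect product of quotients having a unique minimal normal subgroup. So it is enough to consider groups $Q$ of rank at most $r$ whose Fitting subgroup is a $p$-group for some $p$. We obtain them from $\mathcal Y(r')$, for a bounded $r'$, by a bounded number of the operations of Lemma \ref{good} with bounded $m$.

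Let $E$ be the product of the components of $Q$. Each simple factor of $E/Z(E)$ has even order, so there are at most $r$ of them. By the classification, a non-abelian simple group of rank at most $r$ either has bounded order or is of Lie type, of bounded Lie rank, over an extension of bounded degree of a prime field $\F_\ell$ with $\ell\ge5$. Its Schur multiplier and outer automorphism group have bounded order. In the second case its universal covering group is $\bS(\F_\ell)$, with $\bS$ of bounded dimension (see \cite{GLS}). Thus $E$ is a quotient, by a subgroup of bounded order, of a direct product of groups of bounded order and groups in $\mathcal Y(r')$. So the groups $E$ form a good class.

Put $C=C_Q(E)$. The subgroup $EC$ has bounded index in $Q$, and it is a quotient of $E\times C$ by a subgroup of bounded order. It remains to treat the groups $C$.

The generalized Fitting subgroup of $C$ is $P=O_p(C)$, so $C_C(P)\le P$. The kernel of the action of $C$ on $P/\Phi(P)$ is therefore a $p$-group, and it equals $P$. Hence $H=C/P$ embeds in $\GL_r(\F_p)$ and $O_p(H)=1$. If $p\le3$, then $P\in\mathcal Y(r)$ has bounded index in $C$. So let $p\ge5$.

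By Larsen and Pink \cite[Theorem 0.2]{LP}, $H$ has normal subgroups $T\le H_1$ such that $|H:H_1|$ is bounded, $T$ is an abelian $p'$-group, and $H_1/T$ is a direct product of simple groups of Lie type in characteristic $p$. Since $H$ permutes the at most $r$ weights of $T$, the subgroup $H_0=C_{H_1}(T)$ has bounded index. The group $H_0/T$ is a product of some of these simple groups. So $H_0=[H_0,H_0]T$, and $[H_0,H_0]$ is a perfect central extension of $H_0/T$.

Consequently there is an epimorphism $\bS(\F_p)\times T\to H_0$, with $\bS$ of bounded dimension. Its kernel embeds in the centre of $\bS(\F_p)$, and so has bounded order. Let $C_0$ be the preimage of $H_0$ in $C$. The fibre product of $C_0$ and $\bS(\F_p)\times T$ over $H_0$ belongs to $\mathcal Y(r')$ for a bounded $r'$. It maps onto $C_0$ with kernel of bounded order, and $C_0$ has bounded index in $C$. By Proposition \ref{Ygood} and Lemma \ref{good}, the groups $C$ form a good class.
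\end{proof}

\end{document}
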